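\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cQ{\mathcal{Q}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}

\begin{document}

\title{Enhanced dissipation uniformly in the viscosity for\\ Navier--Stokes equations with Kraichnan transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the velocity form of the Navier--Stokes equations on $\T^d$, $d=2,3$, with a fixed Kraichnan transport noise of spatial regularity $\alpha<(4-d)/6$ and arbitrary intensity $\kappa>0$. The energy of every Leray solution decays exponentially at a rate of order $\kappa$. The rate depends neither on the viscosity nor on the initial velocity, and the prefactor is independent of the viscosity. Kinetic energy is therefore dissipated anomalously for all nonzero $L^2$ data. We also prove strong compactness in the inviscid limit; the limits are weak solutions of the stochastic Euler equations with strictly decreasing energy.
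\end{abstract}

\section{Introduction}

An incompressible flow can move the variance of a passive scalar to small scales, where a diffusivity $\nu>0$ removes it in a time much shorter than $\nu^{-1}$. This is known as enhanced dissipation; see \cite{CKRZ} for deterministic flows and \cite{BBPS,GY} for random ones. The dissipation is called anomalous if the time stays bounded as $\nu\to0$. We investigate both phenomena for the kinetic energy of the stochastic Navier--Stokes equations
\begin{equation}\label{SNS}
\left\{\begin{aligned}
&\d u+u\cdot\nabla u\,\d t+\d\nabla p=\nu\Delta u\,\d t+\circ\,\d W_t\cdot\nabla u,\\
&\nabla\cdot u=0,\qquad u|_{t=0}=u_0
\end{aligned}\right.
\end{equation}
on $\T^d$, $d=2,3$. Here $W$ is a divergence free Gaussian field of intensity $\kappa$, Brownian in time. The noise is in Stratonovich form, so it does not appear in the energy balance.

One approach is the scaling limit of Galeati \cite{Gal}, developed in \cite{FL,FGL}, in which a noise carried by high Fourier modes acts as an extra viscosity. In this way Luo \cite[Theorem 2.3]{Luo} proved the following for $d=2$. Given $\nu,\lambda,L>0$ and $p\ge1$, there is a noise such that $\|u_t\|_{L^2}\le\Xi e^{-\lambda t}\|u_0\|_{L^2}$, with $\E\,\Xi^p<\infty$, whenever $\|u_0\|_{L^2}\le L$. The noise depends on $\nu$ and $L$: the proof needs $\kappa\gg L\nu^{-1/2}$ and frequencies much larger than $\nu^{-1/2}$. For larger data the fast decay is obtained only after a time of order $\nu^{-1}\log(\|u_0\|_{L^2}/L)$. Agresti \cite{Agr26} has recently obtained global smoothness with high probability, together with enhanced dissipation, for $d=3$. There the viscosity is fixed and the noise is chosen according to a subcritical norm of the data; see also \cite{ABL}. Scaling limits give anomalous dissipation too, either with a noise that varies with $\nu$ \cite{Agr24}, or with a time-dependent noise whose intensity blows up in finite time \cite{HPZZ}. The latter result covers Leray solutions of \eqref{SNS} in both dimensions.

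A second approach fixes a spatially rough noise of Kraichnan type. For passive scalars, anomalous dissipation and regularization are proved in \cite{Row24,GGM,DGP,Row25}, and a linear vector model is studied in \cite{BGM}. Starting with Coghi and Maurelli \cite{CM}, such estimates have been applied to 2D equations in which the noise transports a scalar vorticity. In particular, Galeati, Luongo and Pappalettera \cite{GLP} proved anomalous dissipation of enstrophy, and Luo and Tang \cite{LT} obtained anomalous regularity and dissipation on the torus. In these dissipation results the a priori bound on the vorticity makes the nonlinearity weaker than the noise at small scales.

No such bound is available for \eqref{SNS}. We show nevertheless that a fixed Kraichnan noise of regularity $\alpha<(4-d)/6$ gives
\begin{equation}\label{intro-main}
\E\sup_{t\ge0}e^{c\kappa t}\|u_t\|_{L^2}^2\le C\exp\big(C(\|u_0\|_{L^2}/\kappa)^\beta\big)\|u_0\|_{L^2}^2,
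\qquad \beta=\frac{4\alpha}{4-d-4\alpha},
\end{equation}
for all $\nu,\kappa>0$ and all Leray solutions, with $c$ and $C$ independent of $\nu$, $\kappa$ and $u_0$. To our knowledge, anomalous dissipation of kinetic energy for \eqref{SNS} with a fixed, time-homogeneous noise was not known in either dimension.

The main difficulty is that the energy is supercritical with respect to the noise, even for $d=2$. At frequency $N$ the noise acts at rate $\kappa N^{2-2\alpha}$, whereas an amount $r$ of energy concentrated at that scale turns over at rate $N^{1+d/2}r^{1/2}$. The noise is therefore certain to dominate only if
\begin{equation}\label{threshold}
r\ll\kappa^2N^{-2s_0},\qquad s_0:=\frac d2-1+2\alpha>0 .
\end{equation}
We measure the energy above frequency $N$ by a quadratic form $X=\<u,mu\>$, where $m$ is a Fourier multiplier, and apply It\^o's formula to $rX/(r+X)$. This function saturates at the level \eqref{threshold}, which makes the nonlinearity harmless however large $u$ is. The price is an It\^o correction of the wrong sign, as large as the energy flux produced by the noise. Our key observation is that the drift absorbs this correction when $1/m$ is superharmonic for the transfer of energy between Fourier modes (Lemma \ref{lem-algebra}). We obtain an inequality that bounds the truncated energy above one frequency by the energy lost and the truncated energy above a higher frequency. It can be iterated up to the viscous scale, with bounded constants, if
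\begin{equation}\label{delta}
\delta:=2(1-\alpha-s_0)=4-d-6\alpha>0 .
\end{equation}

Several ingredients have precedents. The description of transport noise by a jump process on Fourier modes is used for scalars in \cite{Gal,LTZ,Row25}. Lemma \ref{lem-super} is a lattice counterpart, with pressure, of the computations for negative Sobolev norms in \cite{CM,GGM,BGM}. Differentiating a bounded function of a norm goes back to Foias, Guillop\'e and Temam \cite{FGT}, and \eqref{threshold} is in the spirit of the dissipation wavenumber of \cite{CS}.

Condition \eqref{delta} says that the regularity $1-\alpha$ of the linear Kraichnan model exceeds the Onsager-critical Sobolev exponent $(d+2)/6$, cf.\ \cite{CCFS}. We do not know whether it is necessary. For $(4-d)/6\le\alpha<(4-d)/4$ we prove enhanced dissipation, but only at a rate $\nu^\gamma$ with $\gamma<1$. We also leave open whether the exponential factor on the right of \eqref{intro-main} can be removed.

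The results are stated in Section \ref{sec-main}. Section \ref{sec-prep} collects deterministic estimates on the noise and the nonlinearity. Exponential decay is proved in Section \ref{sec-decay} and the remaining statements in Section \ref{sec-rest}. The appendix contains the proof of the superharmonicity lemma.

\subsection{Functional setting and noise}

Let $\T^d=\R^d/\Z^d$, $\Z_0^d=\Z^d\setminus\{0\}$ and $e_k(x)=e^{2\pi{\rm i}k\cdot x}$. We denote by $H$ the space of real, divergence free $L^2$ vector fields with zero mean, with norm $\|\cdot\|$ and inner product $\<\cdot,\cdot\>$, and set $V=H\cap H^1$. For $v\in H$ we write $v=\sum_{k\in\Z_0^d}\hat v_ke_k$. For $x\ne0$, $\Pi_x$ is the orthogonal projection onto $x^\perp$. The Leray projection $\Pi$ acts on the $k$-th Fourier mode as $\Pi_k$.

Our noise is that of \cite{Luo}, written in real form. Fix a partition $\Z_0^d=\Z^d_+\cup(-\Z^d_+)$ and orthonormal bases $\{a_{l,i}\}_{i=1}^{d-1}$ of $l^\perp$ with $a_{-l,i}=a_{l,i}$. Let $\theta=\{\theta_l\}_{l\in\Z_0^d}$ be real, depend only on $|l|$, and satisfy $\|\theta\|_{\ell^2}=1$. Set $C_d=d/(d-1)$, and let $\{\xi_n\}$ be an enumeration of the fields
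$$2\sqrt{C_d\kappa}\,\theta_la_{l,i}\cos(2\pi l\cdot x),\qquad 2\sqrt{C_d\kappa}\,\theta_la_{l,i}\sin(2\pi l\cdot x),\qquad l\in\Z_+^d,\ 1\le i\le d-1.$$
Then $W_t=\sum_n\xi_nB^n_t$, where the $B^n$ are independent real Brownian motions. By symmetry $\sum_n\xi_n\otimes\xi_n=2\kappa I_d$. We say that the noise is \emph{of Kraichnan type with exponent $\alpha$} if
\begin{equation}\label{Kraichnan}
\lim_{|l|\to\infty}|l|^{d+2\alpha}\theta_l^2=c_\theta\in(0,\infty).
\end{equation}
Any finite number of modes may be absent.

Put $L_nv=\Pi(\xi_n\cdot\nabla v)$ and $S=\frac12\sum_nL_n^2$. The operators $L_n$ are antisymmetric. The corrector $S$ is symmetric and commutes with translations, so it preserves each Fourier mode. Moreover,
\begin{equation}\label{S-bound}
-2\<Sv,v\>=\sum_n\|L_nv\|^2\le2\kappa\|\nabla v\|^2,\qquad v\in V.
\end{equation}

Unless stated otherwise, the constants $c,C$ and those implicit in $\lesssim$ depend only on $d$ and $\theta$, and on $\gamma$ in the setting of Theorem \ref{thm-intermediate}.

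\section{Main results}\label{sec-main}

The It\^o form of \eqref{SNS} is
\begin{equation}\label{Ito}
\d u=\big[\nu\Delta u+Su-\Pi(u\cdot\nabla u)\big]\d t+\sum_nL_nu\,\d B^n_t .
\end{equation}

\begin{definition}
Let $\nu>0$ and $u_0\in H$. A Leray solution consists of a filtered probability space satisfying the usual conditions, independent Brownian motions $B^n$ for its filtration $(\cF_t)$, and an adapted process $u$ with the following properties. Its paths are weakly continuous in $H$ and belong to $L^2_{\rm loc}([0,\infty);V)$. For every smooth $\varphi\in H$, almost surely for all $t\ge0$,
\begin{equation}\label{weak}
\<u_t,\varphi\>=\<u_0,\varphi\>+\int_0^t\<u_s,u_s\cdot\nabla\varphi+\nu\Delta\varphi+S\varphi\>\,\d s-\sum_n\int_0^t\<u_s,L_n\varphi\>\,\d B^n_s .
\end{equation}
Finally, almost surely, for $s=0$ and for almost every $s>0$,
\begin{equation}\label{energy}
\|u_t\|^2+2\nu\int_s^t\|\nabla u_{t'}\|^2\,\d t'\le\|u_s\|^2\qquad\text{for all }t\ge s.
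\end{equation}
\end{definition}

Leray solutions exist by the usual compactness method, cf.\ \cite{FG,MR}. Indeed, the Galerkin approximations of the Stratonovich equation satisfy the energy identity pathwise, their correctors converge to $S$ on each Fourier mode, and strong convergence in $L^2_{\rm loc}([0,\infty);H)$ gives \eqref{energy}. For $d=2$ the solution is pathwise unique and \eqref{energy} is an equality. Our estimates hold for every Leray solution, however it is constructed.

\subsection{Enhanced dissipation}

Let $\beta$ be as in \eqref{intro-main}; equivalently, $\beta=2\alpha/(1-s_0)$.

\begin{theorem}[Decay uniformly in the viscosity]\label{thm-main}
Let $d\in\{2,3\}$ and assume \eqref{Kraichnan} with $0<\alpha<(4-d)/6$. There exist $c,C>0$, depending only on $d$ and $\theta$, such that for all $\kappa,\nu>0$ and $u_0\in H$, every Leray solution satisfies
\begin{equation}\label{main}
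\E\sup_{t\ge0}e^{c\kappa t}\|u_t\|^2\le C\exp\big(C(\|u_0\|/\kappa)^\beta\big)\|u_0\|^2 .
\end{equation}
In particular, if $p\ge2$, $\lambda>0$ and $\kappa\ge p\lambda/c$, there is a random constant $\Xi$ such that almost surely
$$\|u_t\|\le\Xi e^{-\lambda t}\|u_0\|\quad\text{for all }t\ge0,\qquad\text{and}\qquad \E\,\Xi^p\le C\exp\big(C(\|u_0\|/\kappa)^\beta\big).$$
\end{theorem}

The last assertion gives the conclusion of \cite[Theorem 2.3]{Luo} with one noise for all viscosities and all initial data, and extends it to dimension three. The delay before the decay sets in is at most of order $\kappa^{-1}(1+\|u_0\|/\kappa)^\beta$, where $\beta$ is as small as we wish for small $\alpha$. For more regular noise the same proof gives a rate that is still much larger than $\nu$ as $\nu\to0$.

\begin{theorem}\label{thm-intermediate}
Let $d\in\{2,3\}$, assume \eqref{Kraichnan} with $(4-d)/6\le\alpha<(4-d)/4$, and let $3-\frac{4-d}{2\alpha}<\gamma<1$. Then \eqref{main} holds with the rate $c\kappa$ replaced by $c\kappa\min\{1,\nu/\kappa\}^\gamma$.
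\end{theorem}

The next proposition shows that the order of the rate in Theorem \ref{thm-main} is optimal. It also shows that no fixed noise with finitely many modes, such as those of \cite{Luo}, gives decay uniformly in $\nu$ when $d=2$.

\begin{proposition}\label{prop-sharp}
The following statements do not require \eqref{Kraichnan}.
\begin{itemize}
\item[\rm(i)] Fix $\nu,\kappa>0$. If $\E\|u_t\|^2\le Me^{-\lambda t}\|u_0\|^2$ for all $t\ge0$ and all Leray solutions with $\|u_0\|\le1$, then $\lambda\le8\pi^2(\nu+\kappa)$.
\item[\rm(ii)] If $d=2$, $\sum_l|l|^2\theta_l^2<\infty$ and $u_0\in V$, then $\|u_0\|^2-\E\|u_t\|^2\le2\nu te^{C\kappa t}\|\nabla u_0\|^2$.
\end{itemize}
\end{proposition}

\subsection{Anomalous dissipation and the inviscid limit}

\begin{theorem}\label{thm-anomalous}
Let $d$ and $\theta$ be as in Theorem \ref{thm-main}, let $\kappa>0$ and $u_0\in H\setminus\{0\}$.
\begin{itemize}
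\item[\rm(i)] For all $\nu,T>0$, every Leray solution satisfies
$$\|u_0\|^2-\E\|u_T\|^2\ge c\min\big\{1,\ (\kappa T)^{1/(1-\alpha)},\ (\kappa/\|u_0\|)^{\beta/\alpha}\big\}\|u_0\|^2 .$$
\item[\rm(ii)] Let $0<p\le2$, $0<a<\min\{1-\alpha,\delta/p\}$ and $T>0$. Then $\E\int_0^T\|u_t\|_{H^a}^p\,\d t$ is bounded uniformly over $\nu>0$ and over all Leray solutions starting from $u_0$.
\item[\rm(iii)] For any sequence of Leray solutions starting from $u_0$ with $\nu\to0$, the laws are tight in
$$\mathcal X=L^2_{\rm loc}([0,\infty);H)\cap C([0,\infty);H^{-1}).$$
Every limit point is the law of a weak solution $u$ of the stochastic Euler equations, that is, of \eqref{weak} with $\nu=0$. It satisfies \eqref{main}. Almost surely there is a set of times of full measure on which $u_t\in\bigcap_{a<1-\alpha}H^a$, and on which $\|u_t\|$ is nonincreasing, strictly so as long as it is positive.
\end{itemize}
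\end{theorem}

For $d=2$ the left side in (i) equals $2\nu\,\E\int_0^T\|\nabla u_t\|^2\,\d t$. For $d=3$ it also contains any defect in the energy inequality \eqref{energy}. Concerning (iii), inviscid limits of the 3D equations with transport noise were obtained in \cite{GL} as generalized (dissipative) solutions, and weak solutions were constructed by convex integration in \cite{HLP}. Here the convergence is strong, so the limit satisfies the Euler equations without a defect measure.

\section{Preparations}\label{sec-prep}

\subsection{Action of the noise on quadratic forms}

For distinct $k,j\in\Z_0^d$ and $z\in\mathbb C^d$ define
$$q(k,j;z)=8\pi^2C_d\,\theta_{j-k}^2\,|\Pi_{j-k}k|^2\,|\Pi_jz|^2,$$
and set $q(k,k;z)=0$. One may think of $\kappa q(k,j;\hat v_k)$ as the rate at which the noise moves energy from mode $k$ to mode $j$. We shall use the elementary relations
\begin{equation}\label{geometry}
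|\Pi_{j-k}k|=|\Pi_{j-k}j|\le|k|\wedge|j|,\qquad |j-k|\,|\Pi_{j-k}k|=|j|\,|\Pi_jk| .
\end{equation}
They hold for all distinct nonzero $k,j\in\R^d$. In the second one, both sides equal the area of the parallelogram spanned by $k$ and $j$.

\begin{lemma}\label{lem-algebra}
Let $m=\{m_k\}$ be an even Fourier multiplier, bounded above and below by positive constants. For $v\in V$ put
\begin{gather*}
\cA(v)=\sum_n\<L_nv,[m,L_n]v\>,\qquad \cQ(v)=\sum_n\<v,[m,L_n]v\>^2,\\
\cG(v)=\sum_n\|m^{-1/2}[m,L_n]v\|^2 .
\end{gather*}
Then $\cQ(v)\le\<v,mv\>\,\cG(v)$, and
\begin{equation}\label{AG}
\cA(v)=\kappa\sum_{k,j}q(k,j;\hat v_k)(m_j-m_k),\qquad
\cG(v)=\kappa\sum_{k,j}q(k,j;\hat v_k)\frac{(m_j-m_k)^2}{m_j}.
\end{equation}
Consequently,
\begin{equation}\label{A-G}
\cA(v)-\cG(v)=\kappa\sum_km_k^2\sum_jq(k,j;\hat v_k)\Big(\frac1{m_k}-\frac1{m_j}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\cQ$ is the Cauchy--Schwarz inequality for $\<m^{1/2}v,m^{-1/2}[m,L_n]v\>$. Next let
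$$T_{l,i}v=\Pi(e_la_{l,i}\cdot\nabla v)=2\pi{\rm i}\sum_{k\ne-l}(a_{l,i}\cdot k)\,\Pi_{k+l}\hat v_k\,e_{k+l}.$$
The mode $k=-l$ does not contribute because $a_{l,i}\cdot l=0$. The expansion of $[m,T_{l,i}]v$ has the additional factor $m_{k+l}-m_k$. The two operators $L_n$ associated with $(l,i)$ are
$$\sqrt{C_d\kappa}\,\theta_l(T_{l,i}+T_{-l,i})\qquad\text{and}\qquad-{\rm i}\sqrt{C_d\kappa}\,\theta_l(T_{l,i}-T_{-l,i}).$$
When their contributions to $\cA$ or $\cG$ are added, the mixed terms cancel. Thus, with the Hermitian inner product, we may replace $L_n$ by $T_{l,i}$ and $\sum_n$ by $2C_d\kappa\sum_{l\in\Z_0^d}\sum_i\theta_l^2$. Parseval's identity and $\sum_i(a_{l,i}\cdot k)^2=|\Pi_lk|^2$ give \eqref{AG}. Finally,
$$(m_j-m_k)-\frac{(m_j-m_k)^2}{m_j}=m_k^2\Big(\frac1{m_k}-\frac1{m_j}\Big),$$
which proves \eqref{A-G}.
\end{proof}

In view of \eqref{A-G}, we want $1/m$ to be superharmonic for the rates $q$. The following lemma, proved in the appendix, provides such a function outside a finite set.

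\begin{lemma}\label{lem-super}
Assume \eqref{Kraichnan} with $0<\alpha<1/2$. There is $k_0$, depending only on $d$ and $\theta$, such that for all $|k|\ge k_0$ and all $z\in\mathbb C^d$ with $z\cdot k=0$,
$$\sum_jq(k,j;z)\big(|k|^{-3}-|j|^{-3}\big)\ge0 .$$
\end{lemma}

From now on, for real $N\ge1$, we take
\begin{equation}\label{m}
m_k=\frac{|k|^3}{N^3+|k|^3},\qquad X_N(v)=\<v,mv\>,\qquad Z_N(v)=\sum_{|k|\le N}|k|^2|\hat v_k|^2 .
\end{equation}

\begin{lemma}\label{lem-noise}
Assume \eqref{Kraichnan} with $0<\alpha<1/2$. There is $N_1$, depending only on $d$ and $\theta$, such that for $N\ge N_1$ and $v\in V$,
$$\cA(v)-\cG(v)\ge-C\kappa X_N(v),\qquad \cG(v)\ge c\kappa N^{-2\alpha}Z_N(v).$$
\end{lemma}

\begin{proof}
Since $1/m_k=1+N^3|k|^{-3}$, the terms of \eqref{A-G} with $|k|\ge k_0$ are nonnegative. For $|k|<k_0$ we use $\sum_jq(k,j;z)\lesssim|k|^2|z|^2$ and $N^3m_k\le|k|^3$. The $k$-th term is then at least $-C\kappa k_0^5m_k|\hat v_k|^2$. This proves the first inequality.

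For the second, let $|k|\le N$ and $z\cdot k=0$. If $|j|\ge2N$, then $m_k\le1/2$ and $m_j\ge8/9$, so that $(m_j-m_k)^2/m_j\ge1/9$. It is therefore enough to show that
\begin{equation}\label{far}
\sum_{|j|\ge2N}q(k,j;z)\ge cN^{-2\alpha}|k|^2|z|^2 .
\end{equation}
As $q(k,j;z)=q(k,j;{\rm Re}\,z)+q(k,j;{\rm Im}\,z)$, we may assume that $z$ is a real unit vector. Consider the lattice points $j$ in the ball of radius $N$ centered at $4N(k/|k|+z)/\sqrt2$. They satisfy $|j|\ge3N$ and $2N\le|j-k|\le6N$. Since $\arcsin(1/4)<\pi/12$, their angles with $k$ and with $z$ lie in $[\pi/6,\pi/3]$. Hence $|\Pi_jz|\ge1/2$, and $|\Pi_{j-k}k|\ge|k|/4$ by \eqref{geometry}. For large $N$ there are at least $cN^d$ such points, and $\theta_{j-k}^2\ge cN^{-d-2\alpha}$ for each of them. This gives \eqref{far}.
\end{proof}

\subsection{Estimate on the nonlinear flux}

The flux of energy through frequency $N$ can be bounded in terms of $X_N$ alone, with no reference to the total energy.

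\begin{lemma}\label{lem-flux}
For $d\in\{2,3\}$, $N\ge1$ and $v\in V$,
$$|\<mv,v\cdot\nabla v\>|\le CN^{1+d/2}X_N(v)^{3/2}.$$
\end{lemma}

\begin{proof}
By density we may take $v$ to be a trigonometric polynomial. We have $2\<mv,v\cdot\nabla v\>=\<v,[m,v\cdot\nabla]v\>$, and $\hat v_l\cdot k=\hat v_l\cdot j$ when $j=k+l$. With $w_k=m_k^{1/2}|\hat v_k|$ it follows that
$$|\<mv,v\cdot\nabla v\>|\le\pi\sum_{j=k+l}\Gamma(k,j)\,w_kw_jw_l,\qquad
\Gamma(k,j)=\frac{(|k|\wedge|j|)\,|m_j-m_k|}{\sqrt{m_km_jm_l}},$$
where $k,j,l\in\Z_0^d$. Put $g_k=|k|(1-m_k)/\sqrt{m_k}$. We claim that
\begin{equation}\label{Gamma}
\Gamma(k,j)\le56\,(g_k+g_j+g_l).
\end{equation}
By symmetry assume $|k|\le|j|$. If $|j|\ge2|k|$, then $|l|\ge|j|/2$, so $m_l\ge m_j/8$. Since $m_j-m_k\le m_j(1-m_k)$, we get $\Gamma(k,j)\le\sqrt8\,g_k$. If $|j|\le2|k|$, then
$$m_j-m_k=m_k(1-m_j)\Big(\frac{|j|^3}{|k|^3}-1\Big)\le7m_k(1-m_j)\frac{|l|}{|k|}.$$
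Here $m_k\le\sqrt{m_km_j}$, and $1-m_j\le8(1-m_l)$ because $|l|\le2|j|$. Thus $\Gamma(k,j)\le56\,g_l$, and \eqref{Gamma} is proved.

By the inequalities of Young and Cauchy--Schwarz, the sum is at most $C\|gw\|_{\ell^1}\|w\|_{\ell^2}^2\le C\|g\|_{\ell^2}X_N(v)^{3/2}$. Finally, since $1<d<4$,
$$\|g\|_{\ell^2}^2\lesssim N^3\sum_{|k|\le N}|k|^{-1}+N^6\sum_{|k|>N}|k|^{-4}\lesssim N^{d+2}.$$
This completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm-main} and \ref{thm-intermediate}}\label{sec-decay}

We prove the two theorems together. Assume $0<\alpha<(4-d)/4$, so that $\alpha<1/2$ and $0<s_0<1$. Fix $\gamma\in[0,1)$ with $\delta+2\alpha\gamma>0$, where $\delta=4-d-6\alpha$, and put
$$\mu=\kappa\min\{1,\nu/\kappa\}^\gamma .$$
In Theorem \ref{thm-main} we take $\gamma=0$, so that $\mu=\kappa$.

Let $u$ be a Leray solution with $u_0\ne0$. We need a regular version of its energy. The function $s\mapsto\|u_s\|^2$ is nonincreasing on the set of full measure where \eqref{energy} holds. Hence
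$$\cE_t=\lim_{\eps\downarrow0}\frac1\eps\int_t^{t+\eps}\|u_s\|^2\,\d s$$
exists for all $t\ge0$, and it is the right limit of $\|u_s\|^2$ along that set. The process $\cE$ is adapted and right continuous, and $\cE_t+2\nu\int_0^t\|\nabla u_s\|^2\,\d s$ is nonincreasing. Weak continuity of $u$ and \eqref{energy} give
\begin{equation}\label{version}
\|u_t\|^2\le\cE_t\quad\text{for all }t,\qquad\text{with equality for $t=0$ and for almost every $t$.}
\end{equation}

In the next two subsections $\rho\le\tau$ are bounded stopping times, and for $r>0$ we set
$$D(r)=\E\big[(\cE_\rho-\cE_{\tau-}+r)\one_{\{\rho<\tau\}}\big].$$

\subsection{An estimate at a single scale}

\begin{proposition}\label{prop-single}
For $N\ge N_1$ and $r>0$,
\begin{multline*}
\kappa N^{-2\alpha}\,\E\int_\rho^\tau Z_N(u_t)\one_{\{X_N(u_t)\le r\}}\,\d t\\
\lesssim D(r)+\big(\kappa+N^{1+d/2}r^{1/2}\big)\,\E\int_\rho^\tau\big(X_N(u_t)\wedge r\big)\,\d t .
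\end{multline*}
\end{proposition}

\begin{proof}
Let $m$ be given by \eqref{m} and define
$$Y_t=\cE_t-\|(1-m)^{1/2}u_t\|^2 .$$
By \eqref{version}, $Y_t\ge X_N(u_t)\ge0$ for all $t$, and $Y_t=X_N(u_t)$ for almost every $t$.

The drift in \eqref{Ito} belongs to $L^2_{\rm loc}([0,\infty);H^{-3/2})$, by \eqref{S-bound} and the bound $\|u\cdot\nabla u\|_{H^{-3/2}}\lesssim\|u\|\,\|u\|_{L^6}$. The multiplier $(1-m)^{1/2}$ maps $H^{-3/2}$ into $L^2$. Therefore $(1-m)^{1/2}u$ is a continuous It\^o process in $H$, and It\^o's formula applies to its squared norm. For $v\in V$ we have
$$\<v,v\cdot\nabla v\>=0,\qquad\<v,L_nv\>=0,\qquad2\<v,Sv\>+\sum_n\|L_nv\|^2=0,$$
and, by the antisymmetry of $L_n$,
$$2\<mv,L_nv\>=\<v,[m,L_n]v\>,\qquad2\<mv,Sv\>+\sum_n\<L_nv,mL_nv\>=\cA(v).$$
Since $u_t\in V$ for almost every $t$, we obtain
\begin{equation}\label{dY}
\d Y=\d\cE+\Big[2\nu\|(1-m)^{1/2}\nabla u\|^2+\cA(u)-2\<mu,u\cdot\nabla u\>\Big]\d t+\d M,
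\end{equation}
where $M$ is a continuous local martingale with $\d[M]_t=\cQ(u_t)\,\d t$. As $\cQ(u)\le8\kappa\|u_0\|^2\|\nabla u\|^2$, its quadratic variation is bounded by \eqref{energy}, so $M$ is a square integrable martingale.

Let $\phi(y)=ry/(r+y)$. For $y\ge0$,
$$0\le\phi(y)\le r,\qquad\phi'(y)=\frac{r^2}{(r+y)^2}\in(0,1],\qquad\frac12\phi''(y)=-\frac{\phi'(y)}{r+y}.$$
On $\{\rho<\tau\}$ apply It\^o's formula to $\phi(Y_{\tau-})-\phi(Y_\rho)$, which is at most $r$. The jumps of $Y$ are those of $\cE$. Since $\phi$ is $1$-Lipschitz, the continuous part and the jumps of $\cE$ together contribute at least $-(\cE_\rho-\cE_{\tau-})$. Dropping the nonnegative viscous term in \eqref{dY} and taking expectations, we find
\begin{equation}\label{Ito-phi}
\E\int_\rho^\tau\phi'(X)\Big[\cA(u)-\frac{\cQ(u)}{r+X}-2\<mu,u\cdot\nabla u\>\Big]\d t\le D(r),\qquad X=X_N(u_t).
\end{equation}
By Lemmas \ref{lem-algebra} and \ref{lem-noise},
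$$\cA-\frac{\cQ}{r+X}\ge\cA-\cG+\frac r{r+X}\,\cG\ge-C\kappa X+\frac r{r+X}\,c\kappa N^{-2\alpha}Z_N .$$
The nonlinear term is bounded by Lemma \ref{lem-flux}. It remains to insert into \eqref{Ito-phi} the inequalities
$$\phi'(X)\frac r{r+X}\ge\frac18\one_{\{X\le r\}},\qquad\phi'(X)X\le X\wedge r,\qquad\phi'(X)X^{3/2}\le r^{1/2}(X\wedge r),$$
which are checked separately for $X\le r$ and $X>r$.
\end{proof}

\subsection{Iteration over the scales}

For $K\ge1$ set
$$F_K(v)=\sum_k\min\{1,|k|^2/K^2\}\,|\hat v_k|^2 .$$
All our theorems follow from the next estimate. It requires no bound on the size of the solution.

\begin{proposition}\label{prop-key}
There are $K_*\ge2$ and $c_0>0$, depending only on $d,\theta,\gamma$, such that for all $K\ge K_*$ and $0<r\le c_0\kappa^2K^{-2s_0}$,
\begin{equation}\label{key}
\mu K^{2-2\alpha}\,\E\int_\rho^\tau\big(F_K(u_t)\wedge r\big)\,\d t\le CD(r).
\end{equation}
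\end{proposition}

\begin{proof}
Write $f(K,r)=\E\int_\rho^\tau(F_K(u_t)\wedge r)\,\d t$. Fix $b\ge2$ so large that $3b^{-\delta-2\alpha\gamma}\le1/2$. Let $K\ge N_1$ and $N=bK$. Since $m_k\ge1/2$ for $|k|>N$, we have $F_K\le K^{-2}Z_N+2X_N$. Distinguishing the cases $X_N\le r$ and $X_N>r$ gives
$$F_K\wedge r\le K^{-2}Z_N\one_{\{X_N\le r\}}+2(X_N\wedge r).$$
Also $X_N\le F_N$. Proposition \ref{prop-single} therefore yields
$$f(K,r)\le\Big[2+C'b^2\big(N^{2\alpha-2}+\kappa^{-1}N^{s_0}r^{1/2}\big)\Big]f(N,r)+C'b^2\kappa^{-1}N^{2\alpha-2}D(r),$$
where $C'$ depends only on $d$ and $\theta$. Choose $K_*\ge\max\{2,N_1\}$ and $c_0>0$ such that
$$C'b^2\big(K_*^{2\alpha-2}+b^{s_0}c_0^{1/2}\big)\le1.$$
For every pair $(K,r)$ as in the statement we then have
\begin{equation}\label{step}
f(K,r)\le3f(bK,r)+C\kappa^{-1}K^{2\alpha-2}D(r).
\end{equation}

If $(K,r)$ satisfies the assumptions, so does $(b^nK,r_n)$ with $r_n=b^{-2s_0n}r$, for every $n\ge0$. Moreover $D(r_n)\le D(r)$, and $f(\cdot,r_n)\le b^{2s_0}f(\cdot,r_{n+1})$. Put
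$$y_n=\kappa(b^nK)^{2-2\alpha}f(b^nK,r_n).$$
Since $2s_0-(2-2\alpha)=-\delta$, inequality \eqref{step} gives
\begin{equation}\label{recursion}
y_n\le3b^{-\delta}y_{n+1}+CD(r)\le\tfrac12b^{2\alpha\gamma}y_{n+1}+CD(r).
\end{equation}
The viscosity is used to end the recursion. We have $F_N(u)\le N^{-2}\|\nabla u\|^2$ for all $N$, and $2\nu\,\E\int_\rho^\tau\|\nabla u_t\|^2\,\d t\le D(r)$. Hence $y_n\le(\kappa/\nu)b^{-2\alpha n}D(r)$. Let $n\ge0$ be the least integer with $b^{2\alpha n}\ge\kappa/\nu$. Then $y_n\le D(r)$, and $n$ applications of \eqref{recursion} give
$$y_0\le b^{2\alpha\gamma n}(1+2C)D(r)\lesssim\max\{1,\kappa/\nu\}^\gamma D(r).$$
This is \eqref{key}.
\end{proof}

\subsection{Crossing times and exponential decay}

For $A>0$ define
$$K(A)=\max\Big\{K_*,\Big(\frac{A^2}{c_0\kappa^2}\Big)^{\frac1{2-2s_0}}\Big\},\qquad\sigma(A)=\inf\{t\ge0:\cE_t\le A^2\}.$$
The stopping time $\sigma(A)$ is bounded, because \eqref{energy} and Poincar\'e's inequality give $8\pi^2\nu t\,\cE_t\le\|u_0\|^2$. We next estimate the time the energy needs to cross a thin layer.

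\begin{lemma}\label{lem-cross}
There is a constant $C_1$ with the following property. Let $A>0$ and $K\ge K(A)$, and put
$$\rho=\sigma(A),\qquad\tau=\sigma\big(A\sqrt{1-K^{-2}}\big),\qquad h=C_1\mu^{-1}K^{2\alpha-2}.$$
Then $\E\big[e^{\lambda(\tau-\rho)}\,\big|\,\cF_\rho\big]\le(1-\lambda h)^{-1}$ for $0<\lambda<1/h$.
\end{lemma}

\begin{proof}
Let $\zeta=\tau-\rho$ and $r=A^2K^{-2}$. The assumption on $K$ gives $r\le c_0\kappa^2K^{-2s_0}$. Fix $G\in\cF_\rho$ and $t\ge0$. Let $\rho'$ be the stopping time equal to $(\rho+t)\wedge\tau$ on $G$ and to $\tau$ outside $G$. On $[\rho',\tau)$ we have $A^2-r<\cE\le A^2$. Thus $\cE_{\rho'}-\cE_{\tau-}\le r$ if $\rho'<\tau$, and $F_K(u)\ge K^{-2}\|u\|^2\ge r/2$ almost everywhere on this interval. Proposition \ref{prop-key}, applied to $\rho'\le\tau$, gives for a suitable $C_1$
\begin{equation}\label{residual}
\E\big[\one_G(\zeta-t)_+\big]\le h\,\P\big(G\cap\{\zeta>t\}\big).
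\end{equation}
We conclude as in Khas'minskii's lemma. Note that
$$e^{\lambda\zeta}-1=\lambda\zeta+\lambda^2\int_0^\infty e^{\lambda t}(\zeta-t)_+\,\d t=\lambda\int_0^\infty e^{\lambda t}\one_{\{\zeta>t\}}\,\d t .$$
By \eqref{residual}, the finite number $J=\E[\one_G(e^{\lambda\zeta}-1)]$ satisfies $J\le\lambda h\,\P(G)+\lambda hJ$. Hence $\E[\one_Ge^{\lambda\zeta}]\le\P(G)/(1-\lambda h)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-intermediate}]
Define deterministic sequences by
$$A_0=\|u_0\|,\qquad K_n=K(A_n),\qquad A_{n+1}^2=(1-K_n^{-2})A_n^2,$$
and let $\tau_n=\sigma(A_n)$, so that $\tau_0=0$. The sequence $K_n$ is nonincreasing, hence $A_n\to0$. Let $h_n=C_1\mu^{-1}K_n^{2\alpha-2}$ and $c=(2C_1K_*^{2\alpha})^{-1}$. Then
$$c\mu h_n=\tfrac12(K_n/K_*)^{2\alpha}K_n^{-2}\le\tfrac12K_n^{2\alpha-2}\le\tfrac12 .$$
Every $t$ with $\cE_t>0$ lies in some interval $[\tau_n,\tau_{n+1})$, on which $\|u_t\|^2\le A_n^2\le2A_{n+1}^2$. Successive conditioning and Lemma \ref{lem-cross} give
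\begin{equation}\label{product}
\E\sup_{t\ge0}e^{c\mu t}\|u_t\|^2\le2\sum_{n\ge0}A_{n+1}^2\,\E e^{c\mu\tau_{n+1}}\le2A_0^2\sum_{n\ge0}\prod_{i=0}^n\frac{1-K_i^{-2}}{1-c\mu h_i}.
\end{equation}
Let $n_*$ be the number of indices $i$ with $K_i>K_*$. For $i\ge n_*$ the factor in the product equals $(1-K_*^{-2})/(1-K_*^{-2}/2)$, a constant less than $1$. For $i<n_*$ it is at most $\exp(K_i^{2\alpha-2})$.

For $A=2^{-j}A_0$, $j\ge0$, consider the indices $i<n_*$ with $A_i\in(A/2,A]$. If there are any, the corresponding $K_i$ and $K(A)$ are all comparable to $(A/\kappa)^{1/(1-s_0)}$. There are at most $3K(A)^2$ of them, since each step multiplies $A_i^2$ by at most $\exp(-K(A)^{-2})$. Summing over $j$, we obtain
$$n_*\lesssim(A_0/\kappa)^{2/(1-s_0)},\qquad\sum_{i<n_*}K_i^{2\alpha-2}\lesssim(A_0/\kappa)^{2\alpha/(1-s_0)}=(A_0/\kappa)^\beta .$$
The right side of \eqref{product} is therefore at most $C(1+n_*)\exp(C(A_0/\kappa)^\beta)A_0^2$. The factor $1+n_*$ is absorbed by increasing $C$. This proves \eqref{main} and Theorem \ref{thm-intermediate}.

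For the last assertion of Theorem \ref{thm-main}, take $\Xi=\sup_te^{\lambda t}\|u_t\|/\|u_0\|$. Since $\|u_t\|\le\|u_0\|$, $p\ge2$ and $p\lambda\le c\kappa$, we have $\Xi^p\le\sup_te^{c\kappa t}\|u_t\|^2/\|u_0\|^2$.
\end{proof}

\section{Proofs of Theorem \ref{thm-anomalous} and Proposition \ref{prop-sharp}}\label{sec-rest}

\begin{proof}[Proof of Theorem \ref{thm-anomalous}]
Here $\mu=\kappa$. In Lemma \ref{lem-cross}, $\tau-\rho$ is the amount of time that $\|u_t\|^2$ spends in $((1-K^{-2})A^2,A^2]$. Taking $\lambda=1/(2h)$ there, we find for $A,T>0$ and $K\ge K(A)$ that
\begin{equation}\label{occupation}
\P\Big({\rm Leb}\big\{t:(1-K^{-2})A^2<\|u_t\|^2\le A^2\big\}>T\Big)\le2\exp\Big(-\frac{\kappa TK^{2-2\alpha}}{2C_1}\Big).
\end{equation}

(i) Take $A=\|u_0\|$ and $K=\max\{K(A),(3C_1/(\kappa T))^{1/(2-2\alpha)}\}$. Then $\rho=0$ and $\P(\tau>T)\le2e^{-3/2}<1/2$. On $\{\tau\le T\}$ we have $\|u_T\|^2\le\cE_T\le(1-K^{-2})A^2$. Hence $A^2-\E\|u_T\|^2\ge A^2K^{-2}/2$. This is the assertion, because $2/(1-s_0)=\beta/\alpha$.

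(ii) In this part the constants may also depend on $\kappa,\|u_0\|,T,p$ and $a$. Apply Proposition \ref{prop-key} with $\rho=0$, $\tau=T$, $K\ge K_*$ and $r=c_0\kappa^2K^{-2s_0}$. Since $D(r)\le\|u_0\|^2+c_0\kappa^2$, we get $\E\int_0^T(F_K(u_t)\wedge r)\,\d t\lesssim K^{2\alpha-2}$. As $F_K(u_t)\le\|u_0\|^2$, we have
$$F_K(u_t)^{p/2}\le(F_K(u_t)\wedge r)^{p/2}+\|u_0\|^p\,r^{-1}(F_K(u_t)\wedge r).$$
Jensen's inequality now gives
$$\E\int_0^TF_K(u_t)^{p/2}\,\d t\lesssim K^{-p(1-\alpha)}+K^{-\delta}.$$
Since $p\le2$, we have $\|v\|_{H^a}^p\lesssim\sum_KK^{pa}F_K(v)^{p/2}$, where $K$ runs over $2^nK_*$, $n\ge0$. The resulting series converges by the assumption on $a$.

(iii) We may assume $\nu\le1$. The drift in \eqref{Ito} is bounded in $H^{-3}$ in terms of $\kappa$ and $\|u_0\|$, and $\sum_n\|L_nu\|_{H^{-1}}^2\lesssim\kappa\|u_0\|^2$. By the Burkholder--Davis--Gundy inequality, $\E\|u_t-u_s\|_{H^{-3}}^4$ is at most a constant times $|t-s|^2$ on bounded time intervals, uniformly in $\nu$. Kolmogorov's criterion and the bound $\|u_t\|\le\|u_0\|$ give tightness in $C([0,\infty);H^{-1})$. Part (ii) with $p=2$ and $0<a<\delta/2$, and interpolation between $H^{-1}$ and $H^a$, then give tightness in $\mathcal X$.

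By Skorokhod's theorem we may assume that, along a subsequence, the solutions converge almost surely in $\mathcal X$ to some $u$, together with their Brownian motions. The quadratic term in \eqref{weak} converges because the convergence in $L^2_{\rm loc}([0,\infty);H)$ is strong. The other terms are linear, and $\sum_n\<v,L_n\varphi\>^2\le2\kappa\|\nabla\varphi\|^2\|v\|^2$, so they pass to the limit in the standard way, cf.\ \cite{FG}. Thus $u$ satisfies \eqref{weak} with $\nu=0$. Estimate \eqref{main} and the bounds in (ii) pass to the limit by lower semicontinuity. Taking $p\le\delta$ in (ii) gives the stated regularity.

Almost surely $\|u_t\|$ is nonincreasing outside a null set of times, being a limit of such functions. It remains to show that it takes no positive value on a set of positive measure. For large $K$ put
$$A_i^2=2\|u_0\|^2(1-K^{-2})^{i/2},\qquad J_i=\big((1-K^{-2})A_i^2,A_i^2\big),\qquad0\le i\le K^3 .$$
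Given $\eps>0$, these open intervals cover $[\eps,\|u_0\|^2]$ when $K$ is large enough. By Fatou's lemma, ${\rm Leb}\{t:\|u_t\|^2\in J_i\}$ is a lower semicontinuous function of $u\in\mathcal X$. So the bound \eqref{occupation} holds for the limit, with the interval $J_i$. The probability that $\|u_t\|^2$ equals some constant in $[\eps,\|u_0\|^2]$ on a set of measure greater than $T$ is therefore at most
$$2(K^3+1)\exp\big(-\kappa TK^{2-2\alpha}/(2C_1)\big).$$
Let $K\to\infty$, and then $\eps,T\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-sharp}]
(i) Choose a unit vector $\varphi\in H$, carried by the modes $|k|=1$, which is an eigenvector of $S$. By \eqref{S-bound}, $(\nu\Delta+S)\varphi=-\lambda_1\varphi$ with $0<\lambda_1\le4\pi^2(\nu+\kappa)$. Let $u_0=\eps\varphi$ and $y(t)=\E\<u_t,\varphi\>$. Then \eqref{weak} gives $|y'+\lambda_1y|\le C\eps^2$, so that
$$\big(\E\|u_t\|^2\big)^{1/2}\ge y(t)\ge\eps e^{-\lambda_1t}-C\eps^2t .$$
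Letting $\eps\to0$ gives $Me^{-\lambda t}\ge e^{-2\lambda_1t}$ for all $t$. Hence $\lambda\le2\lambda_1$.

(ii) For $z\cdot k=0$ and $j=k+l$ we have $|\Pi_jz|^2=|z|^2-|l\cdot z|^2/|j|^2$. Insert this into $\sum_jq(k,j;z)(|j|^2-|k|^2)$. In the part containing $|z|^2$, write $|j|^2-|k|^2=2k\cdot l+|l|^2$; the first term cancels under $l\mapsto-l$. In the other part use $|k|^2-|j|^2\le|k|^2$ and $|\Pi_lk|\le|j|$. This gives
$$\sum_jq(k,j;z)(|j|^2-|k|^2)\le16\pi^2C_d\,|k|^2|z|^2\sum_l|l|^2\theta_l^2 .$$
Under the present assumption on $\theta$, the formula for $\cA$ in \eqref{AG} holds with $m_k=|k|^2$ for trigonometric polynomials $v$. Also $\<\Delta v,v\cdot\nabla v\>=0$ in dimension two. The Galerkin approximations of \eqref{Ito} therefore satisfy $\frac{\d}{\d t}\E\|\nabla u_t\|^2\le C\kappa\,\E\|\nabla u_t\|^2$. Passing to the limit, $\E\|\nabla u_t\|^2\le e^{C\kappa t}\|\nabla u_0\|^2$ for the unique solution. The claim follows from the energy equality.
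\end{proof}

\appendix

\section{Proof of Lemma \ref{lem-super}}

Splitting $z$ into real and imaginary parts, we may assume that it is a real unit vector. Put $R=|k|$ and $\omega=k/R$, and define
$$\Phi(y)=|\Pi_y\omega|^2\,|\Pi_{\omega+y}z|^2\,\big(1-|\omega+y|^{-3}\big),\qquad y\in\R^d\setminus\{0,-\omega\},$$
with $\Phi(-\omega)=0$. The sum in the lemma equals $8\pi^2C_dR^{-1-2\alpha}I_R$, where
$$I_R=R^{2\alpha}\sum_{l\in\Z_0^d}\theta_l^2\,\Phi(l/R).$$
We compare it with
$$I=\int_{\R^d}\Phi(y)|y|^{-d-2\alpha}\,\d y .$$
By orthogonal invariance, $I$ does not depend on the orthonormal pair $(\omega,z)$. It suffices to show that $I_R\to c_\theta I$ as $R\to\infty$, uniformly in $(\omega,z)$, and that $I>0$.

\medskip\noindent\emph{Step 1: convergence.} Let $0<\eta<1/2$. By \eqref{Kraichnan}, $\theta_l^2\lesssim|l|^{-d-2\alpha}$ for all $l$. We first remove three regions.
\begin{itemize}
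\item For $|y|<\eta$ we have $|\Phi(y)|\lesssim|y|$. The contribution to $I_R$ is at most $CR^{2\alpha-1}\sum_{0<|l|<\eta R}|l|^{1-d-2\alpha}\lesssim\eta^{1-2\alpha}$ in absolute value.
\item For $|\omega+y|<\eta$, \eqref{geometry} gives $|\Phi(y)|\le|\omega+y|^{-1}$, and $|y|>1/2$. The contribution is at most $CR^{1-d}\sum_{0<|j|<\eta R}|j|^{-1}\lesssim\eta^{d-1}$.
\item For $|y|>1/\eta$ we have $|\Phi(y)|\le1$. The contribution is at most $C\eta^{2\alpha}$.
\end{itemize}
The same bounds hold for the integral $I$, which is therefore absolutely convergent. The remaining region is bounded by three spheres. Near it, $\Phi(y)|y|^{-d-2\alpha}$ is bounded and Lipschitz, uniformly in $(\omega,z)$. In this region $|l|\ge\eta R$, so $|l|^{d+2\alpha}\theta_l^2\to c_\theta$ uniformly. Its contribution to $I_R$ is thus, up to $o(1)$, a Riemann sum of mesh $1/R$ for the corresponding part of $c_\theta I$. Letting $R\to\infty$ and then $\eta\to0$ proves the uniform convergence.

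\medskip\noindent\emph{Step 2: positivity.} Put $x=\omega+y$ and $\psi(x)=|\Pi_x\omega|^2|\Pi_xz|^2$. The function $\psi$ is homogeneous of degree zero and positive almost everywhere. By \eqref{geometry},
$$I=\int_{\R^d}\frac{\psi(x)\,|x|^2\,(1-|x|^{-3})}{|x-\omega|^{d+2+2\alpha}}\,\d x .$$
In the part $|x|<1$ we make the inversion $x\mapsto x/|x|^2$. Its Jacobian is $|x|^{-2d}$, and $\big|x/|x|^2-\omega\big|=|x-\omega|/|x|$. We obtain
$$I=\int_{|x|>1}\frac{\psi(x)\,(1-|x|^{-3})\,\big(|x|^2-|x|^{3-d+2\alpha}\big)}{|x-\omega|^{d+2+2\alpha}}\,\d x .$$
Since $d\ge2$ and $\alpha<1/2$, we have $3-d+2\alpha<2$. Hence $I>0$. \qed

\end{document}
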